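\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\ba}{\mathbf a}
\newcommand{\bfe}{\mathbf e}
\newcommand{\e}{\epsilon}
\newcommand{\dd}{\mathsf d}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\title{The Triangular Abrikosov Lattice is the Ground State\\ at Weak Magnetic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every type II superconductor and every sufficiently small average magnetic field, we show that the triangular Abrikosov lattice is the unique minimizer of the two-dimensional Ginzburg--Landau energy per unit area among all periodic states, whatever the period lattice and the number of vortices per cell. The main tool is a sharp inequality: a state of degree $n$ has at least $|n|$ times the energy of one vortex. It also proves the Jaffe--Taubes conjecture on planar minimizers throughout the type II range.
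\end{abstract}

\section{Introduction}

\subsection{Ginzburg--Landau equations and free energy}

A \emph{state} of a planar superconductor is a smooth pair $u=(\Psi,A)$, with $\Psi:\R^2\to\mathbb C$ and $A:\R^2\to\R^2$. We identify $u$ with its gauge transforms $\Gamma_\gamma u=(e^{i\gamma}\Psi,A+\nabla\gamma)$. Write $\nabla_A=\nabla-iA$, $\rho=|\Psi|$, $B=\curl A$ and $J=\operatorname{Im}(\bar\Psi\nabla_A\Psi)$. The free energy in a region $Q$ is
\[
\cE_Q(u)=\int_Q e(u),\qquad e(u)=\frac12\Big(|\nabla_A\Psi|^2+B^2+\frac{\kappa^2}{2}(1-\rho^2)^2\Big).
\]
Its critical points, called \emph{solutions} below, satisfy the Ginzburg--Landau equations
\[
\cF(u):=\big(-\Delta_A\Psi-\kappa^2(1-\rho^2)\Psi,\ \curl^2A-J\big)=0 .
\]
The perfect superconductor is the solution $U_s=(1,0)$. Throughout, the material is of type II:
\[
\kappa>1/\sqrt2,\qquad \lambda:=2\kappa^2>1,\qquad \mu:=\sqrt\lambda .
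\]

\subsection{Vortices and lattice states}

The \emph{vortex} is the solution $U=(f(r)e^{i\varphi},(1-z(r))\nabla\varphi)$, in polar coordinates, of \cite[Theorem 2]{GS1}. One has $0<f,z<1$ and $z_r<0$ for $r>0$, $f_r>0$ for $r\ge0$, $f(0)=0$ and $z(0)=1$. The functions $1-f$ and $z$ decay exponentially. We denote the magnetic field of $U$ by $H=-z_r/r$ and its energy by $E_1$.

A state is \emph{$\cL$-periodic}, for a lattice $\cL$, if it is the lift of a section and a connection of a Hermitian line bundle over $\T=\R^2/\cL$. Then $\int_\T B=2\pi n$, where $n\in\Z$ is the \emph{degree}, and the average field is $b=2\pi n/|\T|$. The Gibbs energy in an applied field $h$ is $G_h=\cE_\T-2\pi hn$.

Sigal and Tzaneteas \cite{ST} constructed periodic solutions at weak fields. For a lattice of given shape and large spacing, their degree one solution is exponentially close to $U$ in each cell. The construction is perturbative and does not compare this solution with distant states. They expected the triangular shape to have the least energy within their family. We prove that it has the least energy among all periodic states.

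\subsection{First result: The ground state at weak fields}

\begin{thm}\label{thm:main}
For every $\kappa>1/\sqrt2$ there is $R_0=R_0(\kappa)$ with the following properties.
\begin{itemize}
\item[(a)] Let $\cL$ be any lattice with minimal distance $R\ge R_0$. Among $\cL$-periodic states of degree one, $\cE_\T$ has a unique minimizer $U^\cL$, up to translations. It can be placed so that its zero set is $\cL$. In suitable local gauges it is then within $C_ke^{-R}$, in each $C^k$, of the product of the vortices $U(\cdot-s)$, $s\in\cL$.
\item[(b)] Let $\cT=d(\Z+e^{i\pi/3}\Z)$ with $d\ge R_0$, and let $E_\triangle$ be the energy of $U^\cT$ per cell. Let $u$ be periodic with respect to an arbitrary lattice, of arbitrary degree $n$, with the same average field $b=4\pi/(\sqrt3d^2)$ as $U^\cT$. Then
\[
\cE_\T(u)\ge nE_\triangle ,
\]
with equality only if $u$ is a rotated and translated copy of $U^\cT$.
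\end{itemize}
\end{thm}

\noindent\textbf{Discussion of the result.}

1) The degree one solution of \cite{ST} coincides with $U^\cL$, by Proposition \ref{prop:stab} below. So (a) shows that it is the global minimizer in its class, with $R_0$ independent of the shape.

2) Vortex lattices go back to Abrikosov \cite{Abr}. Near the second critical field, the best shape with one vortex per cell tends to the triangular one \cite{TS}. For $\kappa\to\infty$, Sandier and Serfaty \cite{SS} reduced the problem to a Coulomb energy of points. Recent preprints treat the optimality of the triangular lattice among general configurations for that energy \cite{OAI,Rig} and for the lowest Landau level functional \cite{DS,LLL}. These are limiting models. To our knowledge, (b) is the first exact crystallization theorem for the Ginzburg--Landau energy itself.

3) The uniqueness in (b) fails at $\kappa=1/\sqrt2$, where the zeros of a minimizer can be prescribed freely \cite{WY}. We make no claim for $\kappa<1/\sqrt2$. Our $R_0$ is not explicit, and we do not prove (b) for the whole interval $0<b<\kappa^2$.

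\subsection{Second result: A sharp lower bound on the energy}

Consider the compact curve $\mathcal C=\{(f^2,f_r,H)(r):0\le r\le\infty\}\subset\R^3$, which ends at $(1,0,0)$. Put
\[
\cD(u)(x)=\dist\big((\rho^2,|\nabla\rho|,B)(x),\ \mathcal C\big)^2 .
\]
The degree of a planar state with $\rho\to1$ at infinity is the winding number of $\Psi$ on large circles.

\begin{thm}\label{thm:bound}
For every $\kappa>1/\sqrt2$ there is $c>0$ such that every state of degree $n$, on any torus or on the plane, satisfies
\begin{equation}\label{bound}
\cE(u)\ge nE_1+c\int\cD(u).
\end{equation}
On the plane, the infimum of the energy in degree $n$ is $|n|E_1$. For $n=1$ it is attained only by the translates of $U$. For $|n|\ge2$ it is not attained.
\end{thm}

\noindent\textbf{Discussion of the result.}

1) The planar statement is the type II part of the conjecture of Jaffe and Taubes \cite{JT} on minimizers. Rivi\`ere \cite{Riv} proved it for large $\kappa$. Wei and Wu \cite{WW} showed that $U$ is the only possible degree one minimizer for $\kappa$ near $1/\sqrt2$. Gustafson and Sigal \cite{GS1} proved linear stability of $U$ for all $\kappa$. The non-magnetic analogue is due to Mironescu \cite{Mir}.

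2) By \eqref{bound}, $U_s$ minimizes $G_h$ on every torus when $0\le h\le h_{c1}:=E_1/2\pi$. For larger $h$ a single vortex does better on large tori. So the customary definition of $h_{c1}$ gives the true threshold.

\medskip
We prove Theorem \ref{thm:bound} by writing the energy as a sum of squares, in the spirit of Bogomolny \cite{Bog}. The new ingredient is a test function built from the distance to the zeros in the metric $\rho\,|dx|$. Its level sets are controlled by a Gauss--Bonnet inequality of the type of Fiala \cite{Fia} and Hartman \cite{Har}. Zeros of negative degree are handled by a growth process related to \cite{GW} and to the vortex ball construction \cite{Jer,San}.

For Theorem \ref{thm:main}, we use \eqref{bound} to show that Gibbs minimizers consist of well separated vortices. We then compare them with a superposition that is exact on the triangular lattice. What remains is a crystallization problem for points, in which we separate elastic terms from defects as Theil \cite{The} does.

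Section \ref{sec:main} proves Theorem \ref{thm:main}, assuming statements established in Section \ref{sec:key}. Section \ref{sec:bound} and the Appendix prove Theorem \ref{thm:bound} and do not depend on the other two sections. Constants $c,C>0$ may depend on $\kappa$. The disc of radius $r$ about $x$ is $D_r(x)$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Dilute states}

The product of two states is $(\Psi\Psi',A+A')$. Off its zero set a state is determined by $\log\rho$ and $v=J/\rho^2$, and these add under products. We use them to define infinite products, quotients, and the power $u^\zeta$, in which both are multiplied by a function $\zeta$. The vortex \emph{truncated at $r$} is $U^\zeta$, where $\zeta$ is a radial cut-off equal to $1$ on $D_{r-1}$ and to $0$ off $D_r$.

In Section \ref{sec:prod} we fix $\e\in(0,\frac1{10})$ and $c_0>0$ for which, together with all derivatives,
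\begin{equation}\label{decay}
1-f=O(e^{-(1+2\e)r}),\qquad H=c_0K_0(r)+O(e^{-2r})\qquad(r\to\infty).
\end{equation}
Here $K_0$ is the modified Bessel function. Let $\phi(r)=2\pi c_0^2K_0(r)$. For an $r$-separated set $\ba$, with $r$ large, put $V_\ba=\prod_{a\in\ba}U(\cdot-a)$. We show there also that, in bounded local gauges,
\begin{equation}\label{FV}
|\partial^k\cF(V_\ba)|\le C_ke^{-r}.
\end{equation}

Call $u$ \emph{$M$-dilute at $x$} if, in some gauge, it is within $1/M$ in $C^3(D_M(x))$ of $U_s$ or of a translate of $U$. If $M$ is large and $u$ is $M$-dilute at one of its zeros, then this zero is simple, has degree $+1$, and is at distance at least $M$ from the others. Set
\[
\dd_x(u,u')=\inf_\gamma\|\Gamma_\gamma u-u'\|_{H^2(D_1(x))},
\]
where the norm uses the covariant derivatives of $u'$. The next three propositions are proved in Section \ref{sec:key}.

\begin{prop}\label{prop:stab}
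There is $M_0$ with the following property. Let $u$ be a solution and $u'$ a state. Suppose that both are $M_0$-dilute at all points of $D_L(x)$, $L\le\infty$, and have the same zeros there. Then
\[
\dd_x(u,u')^2\le C\int_{D_L(x)}e^{-c|y-x|}|\cF(u')|^2dy+Ce^{-cL}.
\]
There is a single gauge, periodic if both states are and $L=\infty$, in which $\|u-u'\|_{H^2(D_1(y))}\le C\sup_{|y'-y|\le3}\dd_{y'}(u,u')$ for all $y\in D_{L-4}(x)$.
\end{prop}

Let $\mathcal S$ be the set of solutions on $\R^2$ with $\rho\le1$ and $|B|\le\lambda/2$.

\begin{prop}\label{prop:crit}
Every periodic solution with $\Psi\not\equiv0$ lies in $\mathcal S$. For every $M$ there is $M'$ such that any $u\in\mathcal S$ with $\int_{D_{M'}(x)}\cD(u)<1/M'$ is $M$-dilute at $x$.
\end{prop}

\begin{prop}\label{prop:dil}
Fix $M$. Let $\delta:=2\pi h-E_1>0$ be small enough, and let $\cL$ have minimal distance at least $1/\delta$. Then any minimizer of $G_h$ over the $\cL$-periodic states of all degrees is $M$-dilute everywhere. Any two of its zeros $a\ne a'$ satisfy $\phi(|a-a'|)\le2\delta$.
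\end{prop}

Minimizers of $\cE_\T$ in a given degree exist by the direct method, and are smooth. Since $\cE_\T\ge b^2|\T|/2$, minimizers of $G_h$ exist too.

\subsection{One vortex per cell}

Let $u$ be a minimizer as in (a). Testing with a truncated vortex gives $\cE_\T(u)\le E_1+o(1)$ as $R\to\infty$, uniformly in the shape. Hence $\Psi\not\equiv0$, and $\int_\T\cD(u)=o(1)$ by \eqref{bound}. By Proposition \ref{prop:crit}, $u$ is $M$-dilute everywhere for any prescribed large $M$, once $R$ is large. So it has exactly one zero per cell, which we move to the origin.

Proposition \ref{prop:stab} with $L=\infty$ shows that two dilute solutions with zero set $\cL$ coincide. With $u'=V_\cL$ it gives $\dd_x(u,V_\cL)\le Ce^{-R}$, by \eqref{FV}. Elliptic regularity gives the same bound in $C^k$. This proves (a). By uniqueness, $U^\cT$ is invariant under rotation by $\pi/3$.

\subsection{Construction of an approximate solution}

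From now on $d$ is large, $|\Omega|=\sqrt3d^2/2$, and $O^*(X)$ denotes a quantity bounded by $Cd^CX$.

Let $U_c$ be the vortex truncated at $2d$. Choose $\zeta$ supported in $D_{0.6d}$, invariant under rotation by $\pi/3$, with derivatives bounded uniformly in $d$, and such that $\sum_{s\in\cT}\zeta(\cdot-s)=1$. Define the \emph{dressed vortex}
\[
\tilde U=U_c\cdot\Big(U^\cT\Big/\prod_{s\in\cT}U_c(\cdot-s)\Big)^{\zeta}.
\]
On $D_{0.4d}$ it equals $U^\cT/\prod_{s\ne0}U_c(\cdot-s)$, so it is smooth. By (a) it differs from $U_c$ only on $D_{0.6d}$, and there by $O(e^{-d})$ in every $C^k$. It is invariant under rotation by $\pi/3$, and
\begin{equation}\label{exact}
\prod_{s\in\cT}\tilde U(\cdot-s)=U^\cT .
\end{equation}
Since $U$ is a critical point, $\cE(\tilde U)=E_1+O^*(e^{-2d})$.

Let $\ba=\{a_i\}$ be a periodic, $(1-\e/4)d$-separated set with $n$ points per cell, and put $r_{ij}=|a_i-a_j|$. Given angles $\vartheta_i$, let $\tilde U_i$ be $\tilde U$ rotated by $\vartheta_i$ and centred at $a_i$. Let $\tilde V=\prod\tilde U_i$.

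For finite index sets $S$ define $\cE_S$ by $\cE(\prod_{i\in S}\tilde U_i)=\sum_{S'\subset S}\cE_{S'}$. Then $\cE_S=0$ unless the discs $D_{2d}(a_i)$, $i\in S$, have a common point. Let $\phi_c\ge0$ be $\phi$ cut off smoothly between $1.3d$ and $1.4d$. Summing over $i$ in one cell, we have
\begin{equation}\label{cluster}
\begin{gathered}
\cE_\T(\tilde V)=n\cE(\tilde U)+\sum_i\Big(\frac12\sum_{j\ne i}\phi_c(r_{ij})+\cR_i\Big),\\
\cR_i:=\sum_{S\ni i,\ |S|\ge2}\frac{\cE_S}{|S|}-\frac12\sum_{j\neq i}\phi_c(r_{ij}).
\end{gathered}
\end{equation}
The term $\cR_i$ depends smoothly on the $(a_j,\vartheta_j)$, involves only those with $r_{ij}\le4d$, and is invariant under rotations and translations. Let $\cR_\triangle$ be its value for $\ba=\cT$ and $\vartheta_j=0$. By \eqref{exact},
\begin{equation}\label{Etri}
E_\triangle=\cE(\tilde U)+3\phi(d)+\cR_\triangle .
\end{equation}
The following estimates are proved in Section \ref{sec:prod}.

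\begin{prop}\label{prop:dress}
The term $\cR_i$ and its first two derivatives in the parameters $(a_j,\vartheta_j)$ are $O^*(e^{-(1+\e/2)d})$. In suitable local gauges, $\cF(\tilde V)$ and its first derivatives in these parameters are $O^*(e^{-0.9d})$.
\end{prop}

\subsection{Many-body terms}

Suppose $D_{3d/2}(a_i)$ contains exactly six other points. Let $\sigma_i$ be the least $s$ such that they lie, respectively, within $s$ of the vertices of some regular hexagon with centre $a_i$ and radius $d$. Otherwise let $\sigma_i=\infty$. Put $s_i=\min(1,\sigma_i)$.

Call $i$ \emph{hexagonal} if $\sigma_i<\e_1d$, where $\e_1$ is a small constant fixed in Lemma \ref{lem:cell}. For such $i$, summing over the six neighbours and identifying $\R^2$ with $\mathbb C$, set
\[
y_i=\sum_j(r_{ij}-d),\qquad \vartheta_i=\frac16\arg\sum_j(a_j-a_i)^6 .
\]
For other $i$ set $y_i=\vartheta_i=0$. This fixes $\tilde V$.

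\begin{lem}\label{lem:many}
There is $\bar c=O^*(e^{-(1+\e/2)d})$, depending only on $\kappa$ and $d$, such that
\[
\sum_i(\cR_i-\cR_\triangle-\bar cy_i)=O^*(e^{-(1+\e/2)d})\sum_is_i^2,\qquad
\int_\T|\cF(\tilde V)|^2=O^*(e^{-1.8d})\sum_is_i^2 .
\]
\end{lem}

\begin{proof}
Let $\bar s_i=\max\{s_j:r_{ij}\le10d\}$, so that $\sum\bar s_i^2\le C\sum s_i^2$. Call $i$ regular if $\bar s_i<1$. Let $P$ be the patch of $\cT$ reached from $0$ in at most seven steps.

If $i$ is regular, we fit the hexagons around $a_i$ together ring by ring. After a rigid motion, this gives points of $\ba$ within $C\bar s_i$ of the sites of $P$, and these include all points of $\ba$ in $D_{6d}(a_i)$. By \eqref{exact} and Proposition \ref{prop:dress}, $\cF(\tilde V)=O^*(e^{-0.9d})\bar s_i$ on $D_{2d}(a_i)$. This bound also holds if $i$ is not regular, and $\cF(\tilde V)=0$ outside all these discs. The second claim follows.

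For regular $i$, the term $\cR_i$ is a fixed smooth function of the points of the patch. Its differential at $P$ vanishes on infinitesimal rigid motions. A triangulated patch is infinitesimally rigid, so this differential is a linear combination of the differentials of the bond lengths $\ell_e$. Thus
\[
\cR_i=\cR_\triangle+\sum_{e}c_e(\ell_e-d)+O^*(e^{-(1+\e/2)d})\bar s_i^2,\qquad c_e=O^*(e^{-(1+\e/2)d}).
\]
By averaging we make $(c_e)$ invariant under the six rotations of $P$. Put $\bar c=\frac16\sum_ec_e$.

Now sum over $i$. Consider a bond such that all sites within $8d$ of it are regular. It occurs in the surrounding patches exactly once in each position parallel to it. Its total coefficient is therefore $\frac13\sum c_e=2\bar c$, which is also its coefficient in $\sum\bar cy_i$. All remaining bonds and all irregular sites lie within $20d$ of a site with $s_j=1$, and each contributes $O^*(e^{-(1+\e/2)d})$.
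\end{proof}

\subsection{An inequality for Voronoi cells}

Define a pressure $\Pi$ and an applied field $h$ by
\begin{equation}\label{press}
\tfrac12\phi'(d)+\bar c+\frac{\Pi d}{2\sqrt3}=0,\qquad 2\pi h=E_\triangle+\Pi|\Omega| .
\end{equation}
As $d\to\infty$, we have $\Pi\sim\sqrt3\,\phi(d)/d$. By \eqref{Etri}, $\delta=2\pi h-E_1\sim\frac32d\,\phi(d)$. Let $\Omega_i$ be the Voronoi cell of $a_i$.

\begin{lem}\label{lem:cell}
If $d$ is large and $\ba$ is $(d-2\log d)$-separated, then for each $i$
\[
\frac12\sum_{j\ne i}\phi_c(r_{ij})-3\phi(d)+\bar cy_i+\Pi(|\Omega_i|-|\Omega|)\ge c\,\Pi s_i^2 .
\]
\end{lem}

\begin{proof}
Let $i$ be hexagonal. Write $r_j=d+x_j$ for the six distances, in cyclic order, and $\omega_j=\pi/3+o_j/d$ for the angles between consecutive neighbours. Then $\sum o_j=0$, and convexity of the tangent gives
\begin{align*}
|\Omega_i|&=\sum_j\Big(\frac{r_jr_{j+1}}4\tan\frac{\omega_j}2-\frac{(r_j-r_{j+1})^2}8\cot\omega_j\Big)\\
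&\ge|\Omega|+\frac d{2\sqrt3}\sum_j x_j+c|o|^2-C|x|^2 .
\end{align*}
The function $\phi$ is convex, and $\phi''\ge c\phi(d)$ on $(0,d+1]$. Hence
\[
\phi(d+x_j)-\phi(d)-\phi'(d)x_j\ge c\phi(d)\min(x_j^2,|x_j|)\ge c\,\Pi x_j^2/\e_1 .
\]
These constants do not depend on the small number $\e_1$. The linear terms cancel by \eqref{press}. For $\e_1$ small enough, what remains is at least $c\Pi(|x|^2+|o|^2)\ge c\Pi s_i^2$.

For other $i$ we use the classical cell bound \cite{FT}: in a $1$-separated planar set, every Voronoi cell has area at least $\sqrt3/2$, with equality only for the regular hexagon of inradius $1/2$. In the equality case, all points other than the six neighbours are at distance at least $\sqrt3$. Rescaling by $d$ and using compactness, we get $|\Omega_i|\ge(1+c)|\Omega|$ whenever $i$ is not hexagonal and $d$ is large. The left side is then at least $c\Pi d^2-3\phi(d)\ge\Pi$.
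\end{proof}

\subsection{Conclusion}

Passing to a sublattice does not affect (b), so we may assume that the period lattice has minimal distance at least $1/\delta$. Let $u_*$ minimize $G_h$ on $\T$. By Proposition \ref{prop:dil}, it is dilute and its zero set $\ba$ is $(d-2\log d)$-separated. Its degree is its number of zeros per cell. If there are none, then $G_h(u_*)\ge0>-\Pi|\T|$.

Otherwise form $\tilde V$ from $\ba$. Since $u_*$ is a critical point, Proposition \ref{prop:stab} gives
\[
\cE_\T(\tilde V)-\cE_\T(u_*)\le C\|\tilde V-u_*\|_{H^2(\T)}^2\le C\int_\T|\cF(\tilde V)|^2 .
\]
Combine this with \eqref{cluster}, \eqref{Etri}, \eqref{press}, Lemmas \ref{lem:many} and \ref{lem:cell}, and $\sum|\Omega_i|=|\T|$. Both error factors in Lemma \ref{lem:many} are $o(\Pi)$, so
\[
G_h(u_*)+\Pi|\T|\ge c\,\Pi\sum_is_i^2 .
\]
Thus $G_h\ge-\Pi|\T|$ for every state on $\T$. For $u$ as in (b) we have $|\T|=n|\Omega|$, and this reads $\cE_\T(u)\ge nE_\triangle$.

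If equality holds, then $u$ minimizes $G_h$ and all its $s_i$ vanish. Its zero set is then a rotated and translated copy of $\cT$. By Proposition \ref{prop:stab}, $u$ is the corresponding copy of $U^\cT$. \qed

\section{Key properties}\label{sec:key}

\subsection{Products of vortices}\label{sec:prod}

The asymptotics in this subsection are close to those of \cite{GS2}. The profile satisfies
\[
\Big(-\Delta+\frac1{r^2}+f^2\Big)\frac zr=0,\qquad \Big(-\Delta+\frac\lambda2f(1+f)\Big)(1-f)=\frac{fz^2}{r^2}.
\]
By comparison, $z$ decays at every exponential rate below $1$, and $1-f$ at every rate below $\min(\mu,2)$. So do their derivatives. Fix $\e<\frac1{10}$ with $1+2\e<\mu$. Then
\[
\mathsf s:=(1-\Delta)H=(1-f^2)H+2ff_rz/r
\]
is positive, radial and $O(e^{-(2+\e)r})$. This gives \eqref{decay}, with $2\pi c_0=\int I_0(|x|)\,\mathsf s\,dx>0$ and $I_0$ the modified Bessel function. The current of $U$ is a rotation of $\nabla H$. So for two vortices at distance $r$,
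\begin{equation}\label{pair}
\int(J_1\cdot J_2+B_1B_2)=\frac1{2\pi}(K_0*\mathsf s*\mathsf s)(r)=\phi(r)+O(e^{-2r}),
\end{equation}
together with derivatives in $r$.

For a product $V$ of states $u_i$, with $X_i=\rho_i^2$, one has
\begin{align*}
2e(V)={}&\sum_i|\nabla_{A_i}\Psi_i|^2\prod_{l\ne i}X_l+\sum_{i\ne j}\Big(J_i\cdot J_j+\frac14\nabla X_i\cdot\nabla X_j\Big)\prod_{l\ne i,j}X_l\\
&+\Big(\sum B_i\Big)^2+\frac\lambda4\Big(1-\prod X_i\Big)^2 .
\end{align*}
Let the $u_i$ be vortices or dressed vortices with $r$-separated centres $a_i$. Then $J_i$ and $B_i$ are $O(e^{-|x-a_i|})$, while $1-X_i$ and $|\nabla_{A_i}\Psi_i|^2$ are $O(e^{-(1+\e)|x-a_i|})$, together with derivatives. For dressed vortices this uses $e^{-d}\le e^{-5|x|/3}$ on $D_{0.6d}$. Expanding in the $1-X_i$ gives
\begin{equation}\label{dens}
e(V)=\sum_ie(u_i)+\sum_{i<j}(J_i\cdot J_j+B_iB_j)+O(e^{-(1+\e)r}).
\end{equation}
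Indeed, every omitted term has either two fast decaying factors with distinct centres, or three decaying factors with distinct centres. The distances from $x$ to two centres add up to at least $r$, and those to three centres add up to at least $3r/2$.

\begin{proof}[Proof of \eqref{FV} and Proposition \ref{prop:dress}]
The quantity $\cE_S$ is the integral of the terms of this expansion that involve exactly the indices in $S$. They are supported in a set of area $O(d^2)$. Each derivative in a parameter costs at most a factor $Cd$. Dressing changes \eqref{pair} by $O^*(e^{-d}e^{-(r_{ij}-0.6d)}+e^{-2d})=O^*(e^{-1.3d})$, and $\phi-\phi_c=O(e^{-1.3d})$. This proves the bounds on $\cR_i$.

Near a point $x$, put every factor whose centre is at distance at least $1$ in the gauge $\Psi_i>0$. It then differs from $U_s$ by a tail of size $O(e^{-|x-a_i|})$. When only one factor is nontrivial, $\cF(V)$ reduces to $\cF(u_i)$. Hence
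\[
\cF(V)=\sum_i\cF(u_i)+O\Big(\sum_{i\ne j}e^{-|x-a_i|-|x-a_j|}\Big)=\sum_i\cF(u_i)+O(e^{-r}),
\]
and this expansion may be differentiated in the same way. Finally, $\cF(U)=0$, and $\cF(\tilde U)=O(e^{-d})$ in every $C^k$.
\end{proof}

\subsection{Local stability}

We use the stability theorem of \cite{GS1} in the following form. The Hessian of $\cE$ at $U$, with the gauge-fixing term $\int(\operatorname{Im}(\bar\Psi w^\Psi)-\operatorname{div}w^A)^2$ added, is a Schr\"odinger operator $L_\#$ with strictly positive essential spectrum. Its kernel is spanned by the two translation modes, whose $\Psi$-components are $(\nabla_A)_1\Psi$ and $(\nabla_A)_2\Psi$. At $U_s$ the corresponding operator is at least $1$.

\begin{proof}[Proof of Proposition \ref{prop:stab}]
We begin with the last assertion. Take nearly optimal gauge functions $\gamma_i$ on unit discs centred on a fine net. If two centres are at most $1$ apart, then $\nabla(\gamma_i-\gamma_j)$ is controlled in $H^2$ on the overlap by the two local distances. Since $\rho\ge c$ somewhere in the overlap, $\gamma_i-\gamma_j$ is controlled in $H^3$ modulo $2\pi$. Now average the $\gamma_i$ with a partition of unity subordinate to the concentric discs of radius $1/2$.

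The main estimate follows by iterating the inequality
\begin{equation}\label{step}
\dd_x\le\tfrac12\sup_{|y-x|\le k}\dd_y+k\|\cF(u')\|_{L^2(D_k(x))}.
\end{equation}
We claim that there is $k$ such that \eqref{step} holds whenever the solution $u$ and the state $u'$ are $k$-dilute and have the same zeros on $D_{2k}(x)$.

Suppose that $u_k,u_k'$ violate \eqref{step} at $x=0$, and put $\varepsilon_k=\dd_0(u_k,u_k')>0$. Their zeros agree, so along a subsequence both converge locally to the same $u_\infty$, which is $U_s$ or a translate of $U$. In particular $\varepsilon_k\to0$. By the first paragraph, $u_k=u_k'+\varepsilon_kw_k$ on $D_{k-4}$, with $w_k$ uniformly bounded in $H^2$ on unit discs. A weak limit $w$ is bounded and solves $\cF'(u_\infty)w=0$. Its component $w^\Psi$ vanishes at the zero of $u_\infty$, if there is one.

Let $\gamma$ be the bounded solution of
\[
(-\Delta+\rho_\infty^2)\gamma=\operatorname{Im}(\bar\Psi_\infty w^\Psi)-\operatorname{div}w^A .
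\]
Then $\tilde w=w-(i\gamma\Psi_\infty,\nabla\gamma)$ is bounded and $L_\#\tilde w=0$. The operator $L_\#$ is coercive outside a large disc. Testing with cut-offs whose gradients are bounded in $L^2$ shows that $\tilde w\in L^2$. So $\tilde w=0$ if $u_\infty=U_s$. In the other case $\tilde w$ is a translation mode with $\tilde w^\Psi=0$ at the centre, and again $\tilde w=0$, because $f_r(0)>0$. Thus $w$ is a gauge mode.

On $D_2$, change the gauge of $u_k$ by a function of size $O(\varepsilon_k)$ in $H^3$, so that $w_k^A$ is divergence free and tangent to the boundary. The limit is now a gauge mode with constant $\gamma$, which we remove by a constant phase. In this gauge the system for $w_k$ is elliptic, and its right side tends to $0$ in $L^2(D_2)$. Hence $w_k\to0$ in $H^2(D_1)$. This contradicts the definition of $\varepsilon_k$.
\end{proof}

\subsection{Minimizers are dilute}

\begin{proof}[Proof of Proposition \ref{prop:crit}]
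On a torus the maximum principle gives $\rho\le1$. The equations also give
\[
\Delta(\pm B+\rho^2/2)\ge\rho^2\big(\pm B-\tfrac\lambda2(1-\rho^2)\big).
\]
So $g=\pm B+(\rho^2-\lambda)/2$ satisfies $\Delta g\ge\rho^2g$. If $\Psi\not\equiv0$, this forces $g\le0$.

By elliptic estimates in local Coulomb gauges, $\mathcal S$ is compact in $C^\infty_{loc}$ modulo gauge. If the second claim failed, a limit of counterexamples would be a solution with $\cD=0$. By Lemma \ref{lem:rigid} below it is $U_s$ or a translate of $U$, which is a contradiction.
\end{proof}

Say that $u$ \emph{minimizes in a disc} if $\int(e-hB)$ over the disc does not decrease when $u$ is replaced by an $H^1$ pair that is gauge equivalent to $u$ near the boundary. The gauge function may be multivalued, so the flux may change by a multiple of $2\pi$.

\begin{lem}[removal of a vortex]\label{lem:remove}
There are $K$ and $r_1$ with the following property. Let $r\ge r_1$ and $\delta=2\pi h-E_1\ge0$. Let $u$ be a solution that minimizes in $D_{4r}(a)$, is $M_0$-dilute on $D_{Kr}(a)$, and has an $r$-separated zero set $\ba$ in $D_{Kr}(a)$. If $a,a'\in\ba$ and $0<|a-a'|\le(1+\e/2)r$, then $\phi(|a-a'|)\le2\delta$.
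\end{lem}

\begin{proof}
For $K$ large, Proposition \ref{prop:stab} and \eqref{FV} give $u=V_\ba+O(e^{-r})$ in $H^2$ on the unit discs in $D_{4r}(a)$. Cut off the error, to get a state equal to $V_\ba$ on $D_{2r}(a)$ and to $u$ off $D_{3r}(a)$. As $u$ is a critical point, this changes the energy by $O(r^2e^{-2r})$.

Next divide by the vortex centred at $a$ and truncated at $2r$. This lowers the flux by $2\pi$, and leaves $V_{\ba\setminus\{a\}}+O(e^{-2r})$ on $D_{2r}(a)$. By \eqref{dens}, \eqref{pair} and minimality,
\[
0\le\delta-\sum_{a''\in\ba\setminus\{a\}}\phi(|a-a''|)+O(r^2e^{-(1+\e)r}).
\]
For large $r$ the error is less than $\frac12\phi(|a-a'|)$.
\end{proof}

\begin{lem}\label{lem:entire}
Let $u\in\mathcal S$ minimize in every disc, with $h=h_{c1}$. Then $u$ is $M$-dilute everywhere, for every $M$.
\end{lem}

\begin{proof}
We may take $M$ large. Call a point bad if $u$ is not $M$-dilute there. Let $\mathcal B$ be a maximal $1$-separated set of bad points, and let $\mathcal N(R)=\#(\mathcal B\cap D_R)$.

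\emph{Step 1: $\mathcal N(R)\le CR^{-1}\cE_{D_{2R}}(u)$ for large $R$.}
Let $I=\int_{\partial D_R}e(u)$. Since $\rho$ is uniformly Lipschitz, the unit neighbourhood of $\{\rho\le1/2\}$ in $\partial D_R$ has length at most $CI$. Put $\omega=\Psi/\rho$ off this neighbourhood, and interpolate the phase inside it with bounded covariant derivative. Then $|\omega|=1$ and, with the derivative taken along the circle,
\[
\int_{\partial D_R}\big(|\nabla_A\omega|^2+|\Psi-\omega|^2\big)\le CI .
\]
Gauge away the normal component of $A$ on the circle. In a collar of width one, interpolate linearly from $\Psi$ to $\omega$, keeping the one-form $A$ independent of the radius. In a second collar, interpolate from $A$ to the flat connection that makes $\omega$ parallel. This joins $u$ to $U_s$ with energy at most $CI$, and can be done on either side of the circle.

Let $n=\deg\omega$. The inward construction is a competitor with $2\pi n$ less flux, so $\cE_{D_R}(u)\le nE_1+CI$. The outward construction is a planar pair of degree $n$, to which \eqref{bound} applies by density. Hence $\int_{D_R}\cD(u)\le CI$. Average over radii in $[3R/2,2R]$ and apply Proposition \ref{prop:crit}.

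\emph{Step 2: $\cE_{D_{2R}}(u)\le C(1+\mathcal N(4R))\log R$.}
For a zero $a$ that is not bad, let $r_a\ge M$ be its distance to the other zeros. Suppose $r_a<\infty$, and put $r=r_a/(1+\e/2)$. By Lemma \ref{lem:remove} with $\delta=0$, the disc $D_{Kr}(a)$ contains either a bad point or a zero $a'$ with $r_{a'}<r$. We repeat this from $a'$ until a bad point appears. The radii decrease geometrically, so the process stops, and $\dist(a,\mathcal B)\le Cr_a$.

It follows that $D_{3R}$ contains $O(1)$ zeros at distance at least $R$ from $\mathcal B$. Also, each point of $\mathcal B$ is the nearest one for $O(1)$ zeros in each dyadic range of distances above $2$. By Proposition \ref{prop:stab} with $u'=U_s$, the energy of unit discs decays exponentially with the distance from the zeros and from $\mathcal B$. Summing gives the claim.

The two steps give $\mathcal N(R)\le CR^{-1}\log R\,(1+\mathcal N(4R))$. Starting from $\mathcal N(R)\le CR^2$, three iterations give $\mathcal N(R)\to0$. So $\mathcal B$ is empty.
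\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dil}]
A minimizer has $G_h\le0$. So $b\le2h$, and $\int_\T\cD\le C\delta|\T|$ by \eqref{bound}. For small $\delta$ this excludes $\Psi\equiv0$, and the minimizer lies in $\mathcal S$.

Suppose that minimizers with $\delta\to0$ fail to be $M$-dilute at some points, which we move to the origin. A subsequence converges in $C^\infty_{loc}$. The limit minimizes in every disc with $h=h_{c1}$, since any competitor can be glued to the members of the sequence at cost $o(1)$. By Lemma \ref{lem:entire} the limit is $2M$-dilute at the origin, which is a contradiction.

Finally, let $r$ be the least distance between zeros. It is large when $\delta$ is small. If $\phi(r)>2\delta$, then discs of radius $4r$ embed in $\T$, and Lemma \ref{lem:remove} gives a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:bound}}\label{sec:bound}

\subsection{A pointwise identity}

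Regard $F=f^2$, $p=f_r$ and $H$ as functions of $t=\int_0^rf$, and let a prime denote $d/dt$. The following is proved in the Appendix. It is where $\lambda>1$ enters the proof of \eqref{bound}.

\begin{prop}\label{prop:profile}
There are smooth functions $\theta,\alpha,m$ on $[0,\infty)$ such that:
\begin{itemize}
\item[(i)] $0<\theta\le-m'$, the functions $m,\alpha,\alpha'$ tend to $0$ at infinity, and $E_1=2\pi\int_0^\infty(-m'-\theta)\,dt$.
\item[(ii)] $\alpha^2<1$ and $\Upsilon:=\frac14\big(\lambda-\alpha^2-\frac{\alpha'^2}{1-\alpha^2}\big)>0$.
\item[(iii)] $\Phi(t,X):=m-\frac12\alpha X=H-\frac12\alpha(X-F)$, and for all $X\in\R$, $\xi\in\R^2$ and unit vectors $\bfe$,
\begin{multline*}
|\xi|^2-|\Phi_t\bfe-\alpha\xi|^2-2\theta\,\bfe\cdot\xi-2\theta'X+\frac\lambda4(1-X)^2-\Phi^2\\
=(1-\alpha^2)|\xi-P\bfe|^2+\Upsilon(X-F)^2,
\end{multline*}
where $P=p+\frac{\alpha\alpha'}{2(1-\alpha^2)}(X-F)$.
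\end{itemize}
\end{prop}

For $n\le0$, \eqref{bound} follows from $\cD\le Ce$. Let $n\ge1$, and let $u$ be a state on a torus. By approximation we may assume that $\Psi$ has finitely many zeros $a_i$, all nondegenerate. Their degrees $n_i=\pm1$ add up to $n$. Let $\dist_\rho$ be the distance on $\T$ defined by the length element $\rho\,|dx|$.

\subsection{A distance function adapted to the zeros}

\begin{lem}\label{lem:growth}
There are $t_i\ge0$ such that $\tau(x)=\min_i\big(t_i+\dist_\rho(a_i,x)\big)$ satisfies $\tau(a_i)=t_i$ and
\[
n(t):=\sum_{t_i<t}n_i\ge\max(n,N(t))\qquad\text{for all }t>0,
\]
where $N(t)$ is the number of components of $\{\tau<t\}$.
\end{lem}

\begin{proof}
Write $\delta_{ij}=\dist_\rho(a_i,a_j)$. At time $T=0$ each index is a cluster, and $r_i=0$. As $T$ grows, $r_i$ grows at unit speed if the cluster of $i$ has positive total degree, and is constant otherwise. When $r_i+r_j=\delta_{ij}$ for $i,j$ in different clusters, we merge those clusters. Some cluster is always positive, so eventually there is only one, and it grows forever.

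Put $t_i=T-r_i$. These numbers are eventually constant, and we use their final values. We have $|t_i-t_j|\le r_i+r_j\le\delta_{ij}$ until $i$ and $j$ are merged, and $t_i-t_j$ is constant afterwards. Hence $\tau(a_i)=t_i$.

For a cluster $Q$ at time $T$ and for $0<t\le T$, form the graph with vertices $\{i\in Q:t_i<t\}$, joining $i$ and $j$ if $t_i+t_j+\delta_{ij}<2t$. We claim that the total degree of its vertices is at least the degree of $Q$, and at least its number of components. Each step of the process preserves this claim:
\begin{itemize}
\item While $Q$ is positive, its $t_i$ are fixed. For the new values of $t$, the graph contains all of $Q$ and is connected by the pairs at which the mergers occurred.
\item While $Q$ is not positive, its $t_i$ all increase by the same amount. The graphs are shifted in $t$, and the new initial ones are empty.
\item In a merger, degrees add, and the number of components is subadditive.
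\end{itemize}
Finally, $\{\tau<t\}$ is the union of the $\dist_\rho$-balls of radii $t-t_i$ about the $a_i$. These balls are connected, and those of joined vertices intersect.
\end{proof}

Almost everywhere $\nabla\tau=\rho\,\bfe$ with $|\bfe|=1$.

\begin{lem}\label{lem:GB}
$\displaystyle\int_\T\big(\theta'(\tau)\rho^2+\theta(\tau)\,\bfe\cdot\nabla\rho\big)+2\pi\int_0^\infty\theta N\,dt\ge0$.
\end{lem}

\begin{proof}
We first show that $\tau$ is semiconcave. Let $x$ be at Euclidean distance $r>0$ from the zeros. Take a nearly optimal path $\gamma$ from $x$ to a zero, parametrized by Euclidean length. For $|k|\le r/8$, consider the paths $\gamma(s)\pm(1-2s/r)_+k$. On the part that moves, $|\nabla^l\rho|\le Cr^{1-l}$ for $l\le2$. Adding the lengths of the two paths gives
\[
\tau(x+k)+\tau(x-k)-2\tau(x)\le C|k|^2,
\]
where $C$ depends on $u$ but not on $x$. Since $\tau$ is Lipschitz, $\nabla^2\tau\le C$ in distributions on all of $\T$.

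Let $\tau_\varepsilon$ be a mollification. Then $\nabla^2\tau_\varepsilon\le C$, and the first and second derivatives of $\tau_\varepsilon$ converge almost everywhere to those of $\tau$ in the sense of Alexandrov. Differentiating $|\nabla\tau|=\rho$ gives $\nabla^2\tau(\bfe,\bfe)=\bfe\cdot\nabla\rho$ almost everywhere. Put $\bfe_\varepsilon=\nabla\tau_\varepsilon/|\nabla\tau_\varepsilon|$. The Hessian vanishes almost everywhere on the critical set, so integration by parts gives
\begin{equation}\label{parts}
-\int\theta'(\tau_\varepsilon)|\nabla\tau_\varepsilon|^2=\int\theta(\tau_\varepsilon)\nabla^2\tau_\varepsilon(\bfe_\varepsilon,\bfe_\varepsilon)+\int\theta(\tau_\varepsilon)\nabla^2\tau_\varepsilon(\bfe_\varepsilon^\perp,\bfe_\varepsilon^\perp).
\end{equation}
The left side tends to $-\int\theta'(\tau)\rho^2$. By Fatou's lemma, the first term on the right has upper limit at most $\int\theta(\tau)\,\bfe\cdot\nabla\rho$.

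For the last term, let $Y_\varepsilon$ be the set of $x$ whose component in $\{\tau_\varepsilon\le\tau_\varepsilon(x)\}$ contains no $a_i$. We claim that $|Y_\varepsilon|\to0$. Let $\tau$ be differentiable at a point $x$ that is not a zero. By semiconcavity, $\nabla\tau$ is continuous at $x$. So there is a short segment from $x$ along which $\tau_\varepsilon$ decreases for all small $\varepsilon$, ending at a point $x'$ with $\tau(x')<\tau(x)$. A nearly optimal path joins $x'$ to a zero within a compact subset of $\{\tau<\tau(x)\}$. Thus $x\notin Y_\varepsilon$ for small $\varepsilon$, and the claim follows. The contribution of $Y_\varepsilon$ is at most $C|Y_\varepsilon|$.

The quantity $\nabla^2\tau_\varepsilon(\bfe_\varepsilon^\perp,\bfe_\varepsilon^\perp)$ is $|\nabla\tau_\varepsilon|$ times the curvature of the level line. For a regular value $t$, the Gauss--Bonnet theorem shows that the boundary of each component of $\{\tau_\varepsilon\le t\}$ has total curvature at most $2\pi$. Let $N_\varepsilon(t)$ count the components that contain a zero. By the coarea formula, the complement of $Y_\varepsilon$ contributes at most $2\pi\int\theta N_\varepsilon\,dt$. The function $N_\varepsilon$ is bounded by the number of zeros. For $t\notin\{t_i\}$ we have $N_\varepsilon(t)\le N(t)$ when $\varepsilon$ is small. Letting $\varepsilon\to0$ in \eqref{parts} proves the lemma.
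\end{proof}

\subsection{The lower bound and the case of equality}

The field $v=J/\rho^2$ is integrable, $\curl v=2\pi\sum n_i\delta_{a_i}-B$, and $|\nabla_A\Psi|^2=|\nabla\rho|^2+\rho^2|v|^2$. We test the equation for $\curl v$ with the Lipschitz function $\Phi=\Phi(\tau,\rho^2)$, whose gradient is $\rho(\Phi_t\bfe-\alpha\nabla\rho)$:
\[
4\pi\sum_in_im(t_i)\le\int\Big(B^2+\Phi^2-(B-\Phi)^2+\rho^2|v|^2+|\Phi_t\bfe-\alpha\nabla\rho|^2\Big).
\]
Combine this with Lemma \ref{lem:GB}, and with Proposition \ref{prop:profile}(iii) at $t=\tau$, $X=\rho^2$, $\xi=\nabla\rho$. We obtain
\begin{align*}
\cE_\T(u)\ge{}&2\pi\Big(\sum_in_im(t_i)-\int_0^\infty\theta N\,dt\Big)\\
&+\frac12\int\Big((B-\Phi)^2+(1-\alpha^2)|\nabla\rho-P\bfe|^2+\Upsilon(\rho^2-F)^2\Big).
\end{align*}
By Lemma \ref{lem:growth} and (i), the first line is
\[
2\pi\int_0^\infty\big(-m'\,n(t)-\theta N(t)\big)dt\ge2\pi\int_0^\infty(-m'-\theta)\,n(t)\,dt\ge nE_1 .
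\]
By (i) and (ii), $1-\alpha^2$ and $\Upsilon$ are bounded below by a positive constant, and $|\Phi-H|+|P-p|\le C|\rho^2-F|$. So the last integrand is at least $c\,\cD(u)$. This proves \eqref{bound} on tori.

For a planar state of finite energy, cut off $\log\rho$ and $v$ in an annulus $R<|x|<R+1$. This costs $o(1)$ as $R\to\infty$, and the result embeds in a large torus. So \eqref{bound} holds on the plane.

Products of distant truncated vortices, and complex conjugation, show that the planar infimum is $|n|E_1$. A state of degree $n\ge1$ that attains it is a solution with $\cD=0$. The next lemma therefore completes the proof of Theorem \ref{thm:bound}.

\begin{lem}\label{lem:rigid}
A solution on $\R^2$ with $\cD=0$ almost everywhere is $U_s$ or a translate of $U$.
\end{lem}

\begin{proof}
We have $\rho\le1$, and $\rho\not\equiv0$ because $f_r(0)>0$. If $\rho\equiv1$, then $B=0$ and $u=U_s$. Otherwise $s=f^{-1}(\rho)$ is smooth on the nonempty set $\{0<\rho<1\}$. There $|\nabla s|=1$ and $B=H(s)$, with $f$ and $H$ regarded as functions of the radius.

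The equation $-\Delta\rho+|\nabla B|^2/\rho^3=\frac\lambda2(1-\rho^2)\rho$ holds for both $u$ and $U$. Comparing the two gives $\Delta s=1/s$. So a component of a level set $\{s=s_0\}$ is a circle of radius $s_0$, with $\nabla s$ pointing outward. The gradient lines of $s$ are straight, hence $s=|x-x_0|$ everywhere. Thus $\rho$, $B$ and $J=\curl B$ are those of $U(\cdot-x_0)$.
\end{proof}

\appendix
\section{The vortex profile}

Here we prove Proposition \ref{prop:profile}. The notation is local to this appendix. Put
\[
q=\frac{fz}r,\quad W=\frac\lambda2(1-F),\quad L=rf,\quad a=1-z,\quad \eta=\frac pq,\quad\nu=\frac Hq,\quad w=\frac W{\mu q},
\]
\[
\sigma=1+\eta,\qquad \ell=\frac{1-z\eta}L,\qquad j=\frac{z(1-\eta^2)}L,\qquad g=\mu w-\eta\nu .
\]
These are smooth even functions of $r$, hence smooth functions of $t\ge0$. We have $\eta(0)=1$ and $Lq=Fz$. The radial equations give
\begin{equation}\label{ode}
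\begin{gathered}
F'=2p,\qquad W'=-\lambda p,\qquad H'=-q,\qquad z'=-\nu z,\qquad L'=1+z\eta,\\
q'=-q(\nu+\ell),\qquad\eta'=j-g,\\
(q+p)'=-W-H-\frac aL(q+p),\qquad (q-p)'=W-H-\frac{1+z}L(q-p).
\end{gathered}
\end{equation}
Note that $\int^\infty z/L\,dt<\infty$ and $\int^\infty\nu\,dt=\infty$.

\subsection{Basic inequalities}

The inequality $\eta<1$ below is Proposition 1 of \cite{GS1}.

\begin{lem}\label{lem:basic}
For $t>0$:
\begin{itemize}
\item[(a)] $0<\eta<1$, $\eta$ is nonincreasing (that is, $j\le g$), and $\eta(\infty)=0$;
\item[(b)] $\nu<1$, and $z^2(1-\nu^2)$ is nonincreasing;
\item[(c)] $\eta\nu\le w<\mu\eta\nu$, where the second inequality is strict also at $t=0$, and $\eta\ge z^{\lambda-1}$;
\item[(d)] $w+\nu\le\sigma$ and $w^2\le\eta\sigma$.
\end{itemize}
\end{lem}

\begin{proof}
Differentiating $\eta'=j-g$ gives
\[
\eta''+\Big(2\frac{z\eta}L-2\nu-\ell\Big)\eta'=(\lambda-1)\eta-2(1-\eta^2)\Big(\frac HF+\frac z{L^2}\Big)=:Z .
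\]
The last bracket is positive and decreasing. Suppose $(t_1,t_2)$ is a maximal interval on which $\eta'>0$. If $t_1=0$, then $\eta>1$ on it. If $t_1>0$, then $Z(t_1)\ge0$. In both cases $Z>0$ on the interval, and at $t_2$ if $t_2$ is finite. This forces $t_2=\infty$. Then $W=\lambda\int_t^\infty\eta q\ge\lambda\eta H$, so $\eta'\le z/L-(\lambda-1)\eta(t_1)\nu$. Integration gives a contradiction. Thus $\eta'\le0$. The equation excludes $\eta\equiv1$ on an interval, so $\eta<1$ and $\ell>0$.

Next, $(q^2-H^2)'=-2q^2\ell$ and $(z^2(1-\nu^2))'=-2z^2\nu^2\ell$. Since $q^2-H^2\to0$, this gives (b).

The function $Y=W-\mu\eta H$ satisfies
\[
Y'=\mu\nu Y-\mu(\mu-1)p(1-\nu^2)-\mu Hj\le\mu\nu Y .
\]
It tends to $0$, so it cannot be negative. Thus $w\ge\eta\nu$. Then $\eta'\le z/L-(\mu-1)\eta\nu$, and so $\eta\to0$. Now $W=\lambda\int_t^\infty\eta q<\lambda\eta H$, which says $w<\mu\eta\nu$. It follows that $\eta'\ge-g\ge-(\lambda-1)\eta\nu$, and so $\eta\ge z^{\lambda-1}$.

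For (d), put $s=p+q$. By \eqref{ode},
\[
\big(s^2-(W/\mu+H)^2\big)'\le-2(1-1/\mu)\,qY\le0 .
\]
Since $\eta$ is nonincreasing, we also have
\[
s^2\ge2\int_t^\infty(1+1/\eta)\,pW\ge(1+1/\eta)W^2/\lambda .
\]
These give the two inequalities in (d).
\end{proof}

\subsection{The functions $\theta$, $\alpha$, $m$}

The function $\Sigma=q^2-p^2+W^2/\lambda-H^2$ satisfies $\Sigma'=-2(q^2-p^2)/L$ and tends to $0$. So $\Sigma>0$ on $[0,\infty)$. Define
\[
\beta=\frac{z\Sigma}{2q^2}=\frac z2(1-\eta^2+w^2-\nu^2),\qquad\theta=q\beta,\qquad\alpha=\eta-\beta,\qquad m=H+\frac12\alpha F .
\]
Lemma \ref{lem:basic}(d) gives
\begin{equation}\label{beta}
0<\beta\le z\sigma(1-\nu),\qquad\beta\le\frac z2(\sigma-\nu^2),\qquad\text{and hence}\qquad\frac{\eta-1}2\le\alpha<\eta .
\end{equation}
From \eqref{ode} we get $\beta'=-j+\beta(\nu+2\ell)$ and $\theta'=q(\beta\ell-j)$. Therefore
\begin{align}
\alpha'&=2j-g-\beta(\nu+2\ell),\label{i1}\\
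2\theta'+q\alpha'&=\alpha H-W,\label{i2}\\
2F\theta'&=W^2/\lambda-H^2-\theta^2-(1-\alpha^2)q^2,\label{i3}\\
-m'&=q-\alpha p-\tfrac12F\alpha'=\frac\theta z+\frac F{2q}(W-\alpha H).\label{i4}
\end{align}

\emph{Proof of (i).} Since $W-\alpha H>qg\ge0$, \eqref{i4} gives $-m'\ge\theta$. The limits at infinity follow from $\eta,w,z\to0$ and \eqref{i1}. Let $\chi=f\theta=r\Sigma/2$. Then $e(U)=\chi_r+q^2+H^2$ and $(zH)_r=-r(q^2+H^2)$. Hence
\[
\frac{E_1}{2\pi}=H(0)-\int_0^\infty\chi\,dr=m(0)-\int_0^\infty\theta\,dt .
\]

\emph{Proof of (iii).} Complete the square in $\xi$. The left side becomes $(1-\alpha^2)|\xi-P\bfe|^2+\mathcal P(X)$, where $P=(\theta-\alpha\Phi_t)/(1-\alpha^2)$ and
\[
\mathcal P(X)=\frac\lambda4(1-X)^2-\Phi^2-2\theta'X-\Phi_t^2-(1-\alpha^2)P^2 .
\]
This is a quadratic polynomial with leading coefficient $\Upsilon$. At $X=F$ we have $\Phi=H$, $\Phi_t=\alpha p-q$ and $P=p$. Thus \eqref{i3} says that $\mathcal P(F)=0$, and \eqref{i2} says that $\partial_X\mathcal P(F)=0$.

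\medskip
By \eqref{beta}, $-\frac12<\alpha<1$. To prove (ii) it remains to show that
\[
|\alpha'|<S:=\sqrt{(\lambda-\alpha^2)(1-\alpha^2)} .
\]
We will use $S\ge\mu(1-\alpha^2)$.

\subsection{The upper bound on $\alpha'$}

At $t=0$ we have $j=-\eta'$, so $g=2j$ and $\alpha'(0)<0$. Where $\eta<1/3$ we have $|\alpha|\le1/2$, and
\[
\alpha'\le g\le\mu w\le\tfrac23\mu<\tfrac34\mu\le S .
\]
So at a first point $t_0$ with $\alpha'=S$ we would have $\eta\ge1/3$, and then $\eta+\alpha\ge0$ by \eqref{beta}.

Put $\Xi=q\sqrt{1-\alpha^2}-\frac12F\sqrt{\lambda-\alpha^2}$. By \eqref{i2} and \eqref{i3},
\[
Q:=Fq(S-\alpha')=\frac\lambda4-m^2-\theta^2-\Xi^2 .
\]
At $t_0$, \eqref{i4} gives $\sqrt{1-\alpha^2}\,\Xi=-m'+\alpha\theta\ge(1+\alpha)\theta>0$. In particular $F<2q$. Differentiating the last expression for $Q$, and using $\alpha'=S$ and \eqref{i2}, we find at $t_0$
\[
Q'=2\Xi\Big[(2H+q\ell)\sqrt{1-\alpha^2}+q(\eta+\alpha)\sqrt{\lambda-\alpha^2}\Big]+\theta\big[W-3\alpha H+qS-\alpha^2F\big].
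\]
Consequently
\[
Q'/\theta\ge(W-\alpha H)+(4+2\alpha)H+q\big[2(1+\alpha)(\eta+\alpha)+1-3\alpha^2\big].
\]
The last bracket is positive: use $\eta>\alpha$ if $\alpha\ge0$, and $\alpha>-1/2$ otherwise. So $Q'(t_0)>0$. But $Q>0$ just before $t_0$ and $Q(t_0)=0$, which is a contradiction. Hence $\alpha'<S$ everywhere.

\subsection{The lower bound on $\alpha'$}

Identity \eqref{i1} can be written as $2\alpha'=(1+\alpha)\Gamma_2-(1-\alpha)\Gamma_1$, where
\[
\Gamma_1=\mu w+\nu+\frac{2a\sigma}L,\qquad\Gamma_2=\frac{2(1+z)(1-\eta)}L-\mu w+\nu .
\]
We show that $\Gamma_2\ge0$ and $\Gamma_1<2\mu(1+\alpha)$. These imply $-\alpha'<\mu(1-\alpha^2)\le S$.

\emph{The sign of $\Gamma_2$.} Put $\Lambda=L/(1+z)$ and $T=q\Lambda\Gamma_2=2(q-p)-\Lambda(W-H)$. Then $T(0)=0$ and
\[
T'=-T/\Lambda+(W-H)(1-\Lambda')+\Lambda(\lambda p-q).
\]
By \eqref{ode}, $\Lambda'\le1+\nu\Lambda$. By Lemma \ref{lem:basic}(c), $\lambda p-q\ge(W-H)/\nu$. Where $T<0$ we have $W>H$, and so $T'>\Lambda(W-H)(1/\nu-\nu)>0$. Hence $T\ge0$.

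\emph{A bound on $a/L$.} Fix $t>0$. Let $k=\max(\nu(t),\frac12)$, and let $m_*>0$ be a lower bound for $1/z+\eta$ on $[0,t]$. Then $L\ge m_*\int_0^tz$. By Lemma \ref{lem:basic}(b), the values $z_1,\nu_1$ at earlier times satisfy $z_1^2(1-\nu_1^2)\ge c_*:=z^2(1-k^2)$. Since $z'=-\nu z$,
\[
\int_0^tz\ge\int_z^1\frac{z_1\,dz_1}{\sqrt{z_1^2-c_*}}=\frac{1-z^2}{\sqrt{1-c_*}+zk}.
\]
Now $\sqrt{1-c_*}\le k+(1-z^2)(1-k^2)/(2k)$ and $k\ge\frac12$. Therefore
\begin{equation}\label{aL}
\frac aL\le\frac1{m_*}\Big(k+\frac32a(1-k)\Big).
\end{equation}
This extends to $t=0$ by continuity.

We may always take $m_*=\sigma(t)$. Since $\eta\ge z^{\lambda-1}$, we may take $m_*=2$ if $\lambda\le2$. We may take $m_*=9/5$ if $\lambda\le9/4$, because $z^{-1}+z^{5/4}\ge(9/5)^{5/9}(9/4)^{4/9}$ by the weighted arithmetic--geometric mean inequality.

\emph{The case $\mu\le3$.} By \eqref{beta}, $1+\alpha=\sigma-\beta\ge\sigma(k+a(1-k))$. By \eqref{aL} and $w<\mu\eta\nu$,
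\[
\Gamma_1<\Big(\lambda\eta+1+\frac{2\sigma}{m_*}\Big)k+\frac{3\sigma}{m_*}\,a(1-k).
\]
So it suffices that
\[
3\le2\mu m_*\qquad\text{and}\qquad\lambda\eta+1+2\sigma/m_*\le2\mu\sigma .
\]
Take $m_*=2$ for $\mu\le\sqrt2$, $m_*=9/5$ for $\sqrt2<\mu<3/2$, and $m_*=\sigma$ for $3/2\le\mu\le3$. The first condition then holds. The second is affine in $\eta$ and holds at $\eta=0$. At $\eta=1$ it reads $(\mu-1)(\mu-3)\le0$ in the first and third ranges, and $\mu^2+29/9\le4\mu$ in the second. All of these hold.

\emph{The case $\mu\ge3$.} Take $m_*=\sigma$. We have $w\le\sqrt{\eta\sigma}<\sigma-\frac12$ and $k\le\frac12+\nu^2$. By \eqref{aL} and \eqref{beta},
\[
\frac{\Gamma_1}\mu\le w+a+zk<\sigma+a+z\nu^2\le2\sigma-z(\sigma-\nu^2)\le2(1+\alpha).
\]
This completes the proof of Proposition \ref{prop:profile}. \qed

\end{document}
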